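\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\DontPrintSemicolon
\SetKwProg{Fn}{Function}{:}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Stot}{\mathcal{S}_{\mathrm{tot}}}
\newcommand{\Atot}{\mathcal{A}_{\mathrm{tot}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\bA}{\bar{A}}
\newcommand{\D}{\mathcal{D}}

\title{Warm Starts for Faster Exact Optimization of\\ Discounted Markov Decision Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
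We give faster algorithms for computing an optimal policy of a $\gamma$-discounted Markov decision process with $\Stot$ states and $\Atot$ state-action pairs. Writing $L=\log\frac{\Atot}{1-\gamma}$, we obtain a randomized algorithm with expected running time $\Ot((\Stot\Atot+\Stot^3)L)$ and a deterministic algorithm with running time $\Atot^{2.5+o(1)}L$. The first bound improves on that of Graur, Sidford, and Tu by a factor of about $\Stot$ when $\Atot\ge\Stot^2$, where it is nearly linear in the size of the input for polynomially bounded $1/(1-\gamma)$. Both algorithms replace a sequence of independent approximate solves by the increase of a single bounded potential.
\end{abstract}

\tableofcontents

\section{Introduction}

Discounted Markov decision processes ($\gamma$-DMDPs) are a basic model of sequential decision making and a much studied class of linear programs. We consider the tabular setting. The input lists $\Stot$ states and $\Atot$ actions in total, each with a reward and a distribution over next states, so it consists of $\Theta(\Stot\Atot)$ numbers. Throughout, $L=\log\frac{\Atot}{1-\gamma}$.

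Solving a $\gamma$-DMDP \emph{approximately} is cheap. Up to logarithmic factors, interior point methods (IPMs) reach high accuracy in time $\Stot\Atot+\Stot^{2.5}$ \cite{BLL21} or $\Atot^{9/4+o(1)}$ \cite{CLS19,Bra20}. The latter bound uses the recent results that the matrix multiplication exponent satisfies $\omega\le 9/4$ \cite{Ope26} and that the dual exponent is at least $1/2$ \cite{Uzn26}.

Solving it \emph{exactly}, in a number of operations that does not depend on the rewards or the transition probabilities, has been considerably more expensive. Ye \cite{Ye05} gave the first such algorithm, and policy iteration was later shown to be another \cite{Ye11,HMZ13,Sch16}. The fastest known algorithms are due to Graur, Sidford, and Tu \cite{GST26}. They reduce exact solving to $O(\Atot)$ approximate solves deterministically. With randomization they need $\Ot(\Stot)$ approximate solves and $\Ot(\Stot^{\omega+1}+\Stot^2\Atot)$ additional time.\footnote{We use $\Ot(\cdot)$ to hide $\poly\log(\Atot L)$ factors. Unlike in \cite{GST26}, this includes powers of $\log\log\frac1{1-\gamma}$.} See Table~\ref{tab:times}.

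Many solves are needed in these reductions because the actions can be suboptimal at many unrelated scales, and one solve resolves only the largest. In this paper we ask whether all the scales together can be resolved for about the price of one.

\subsection{Our Results}

We show that they can when there are many actions, and we improve the known running times polynomially for every number of actions.

\paragraph{One Potential for All Scales.}
We maintain values $v$ that are feasible for the rewards scaled by a number $t$. As $t$ grows, the slacks of suboptimal actions grow, and an action is discarded once its slack is large. We measure progress by a barrier minus the error of $v$. This potential cannot be computed, since it involves the optimal values. However, it has a small range, and it can be increased both by improving $v$ and by increasing $t$. With the logarithmic barrier, $O(\Atot L)$ rank-one updates suffice for the entire algorithm.

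\begin{theorem}[Deterministic Algorithm]\label{thm:det}
There is a deterministic algorithm that computes an optimal policy of a $\gamma$-DMDP in the minimum of $\Atot^{2.5+o(1)}L$ and $O(\Stot\Atot^2L)$ time.
\end{theorem}

\paragraph{Randomization for Nearly Linear Time.}
Our main result replaces the logarithmic barrier by the volume of an inscribed ellipsoid, which lowers the range of the potential to $\Ot(\Stot L)$. It uses the random policies of \cite{GST26} to skip the scales at which little happens, and it uses sampling and sketching to read each action only $\Ot(L)$ times on average.

\begin{theorem}[Randomized Algorithm]\label{thm:rand}
There is a randomized algorithm that always returns an optimal policy of a $\gamma$-DMDP and runs in $\Ot((\Stot\Atot+\Stot^3)L)$ expected time.
\end{theorem}

This algorithm does not use fast matrix multiplication. Up to the factor $\Ot(L)$, it costs as much as reading the input and evaluating one policy by Gaussian elimination.

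\begin{corollary}
If $\Atot\ge\Stot^2$ and $1/(1-\gamma)\le\poly(\Atot)$, then a $\gamma$-DMDP can be solved exactly in $\Ot(\Stot\Atot)$ expected time.
\end{corollary}

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|}
\hline
Paper & Running time & Type\\\hline
\cite{Ye05} & $\Atot^4L$ & Deterministic\\
\cite{GST26} & $\Stot^\omega\Atot+\Stot\Atot^2/(1-\gamma)$ & Deterministic\\
\cite{GST26} & $\Atot^{3.25+o(1)}L$ & Deterministic\\
\cite{GST26} & $\Stot\Atot^{2.25+o(1)}L$ & Randomized\\
\cite{GST26} & $(\Stot^2\Atot+\Stot^{3.5})L$ & Randomized\\
\cite{GST26} & $\Stot^{\omega+1}+\Stot^2\Atot+\Stot^{1.5}\Atot/(1-\gamma)$ & Randomized\\\hline
Theorem~\ref{thm:det} & $\min\{\Atot^{2.5+o(1)},\Stot\Atot^2\}L$ & Deterministic\\
Theorem~\ref{thm:rand} & $(\Stot\Atot+\Stot^3)L$ & Randomized\\\hline
\end{tabular}
\caption{Running times for solving $\gamma$-DMDPs exactly, with current matrix multiplication bounds. We omit $\poly\log(\Atot L)$ factors, and also powers of $L$ in the two rows that contain $1/(1-\gamma)$.}
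\label{tab:times}
\end{table}

Every prior bound in Table~\ref{tab:times} is at least $\Stot^2\Atot L$ up to logarithmic factors. Up to lower-order factors, the better of our two bounds is smaller than this by at least $\Stot^{1/5}$ for every $\Atot$, and by $\Stot$ for $\Atot\ge\Stot^2$. For $\Atot=O(\Stot)$ the exponent drops from $3.25$ to $2.5$, and no randomness is needed.

\paragraph{What Remains Open.}
One would like exact solving to match high-accuracy approximate solving for all $\Atot$. We prove this only for $\Atot\ge\Stot^2$. For $\Atot=O(\Stot)$, for example, a factor of $\Stot^{1/4}$ remains. Our algorithms are not black-box reductions, and we count arithmetic operations without bounding the bit lengths of the numbers.

\subsection{Additional Related Work}

\paragraph{Exact Algorithms for LPs.}
Discarding variables on the evidence of an approximate solution goes back to Tardos \cite{Tar86}; see also \cite{DNV20}. Layered least squares IPMs \cite{VY96,ADL25,DKN26} cross long ranges of scales in few steps, as our algorithms do, and they apply to $\gamma$-DMDPs with larger polynomial running times. A very recent preprint \cite{SP26} states a strongly polynomial algorithm for general linear programming. For $\gamma$-DMDPs its bound is $O(\Atot^{50})$, with no dependence on $\gamma$. Our bounds are smaller unless $1-\gamma$ is below about $\exp(-\Atot^{47})$.

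\paragraph{Techniques from Fast IPMs.}
Lazy rank-one updates originate with Karmarkar \cite{Kar84}, and Theorem~\ref{thm:det} uses Sankowski's dynamic matrix inverse \cite{San04}. The barrier behind Theorem~\ref{thm:rand} is a variant of that of Lee and Sidford \cite{LS19}, in the inscribed-ellipsoid form described in \cite{SZ26}. The technically closest work is that of van den Brand, Lee, Sidford, and Song \cite{BLSS20}, who solve tall linear programs \emph{approximately} in a time of the same form as Theorem~\ref{thm:rand}. From that line of work we take the use of heavy hitter sketches over dyadic windows to track slacks. Our gradient estimator is a form of multilevel Monte Carlo \cite{Gil08}. What we add is an amortization across all scales, together with a method whose steps can be paid for by it.

\subsection{Paper Organization}
Section~\ref{sec:prelim} gives notation and two basic lemmas. Section~\ref{sec:det} proves Theorem~\ref{thm:det} and Section~\ref{sec:rand} proves Theorem~\ref{thm:rand}. Appendix~\ref{sec:hh} contains a standard sketching data structure.

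\section{Preliminaries}\label{sec:prelim}

\paragraph{General Notation.}
We write $n=\Stot$, $m=\Atot$, $\Lambda=m/(1-\gamma)$, and $M=\Lambda^2$, so that $L=\log\Lambda$. Logarithms are natural, and $\|\cdot\|$ is the Euclidean or spectral norm. We assume that $m$ exceeds a large absolute constant, since otherwise we can try all policies. All $o(1)$ terms tend to zero as $m\to\infty$, uniformly in the other parameters. Arithmetic operations and comparisons on reals take unit time. The randomized algorithm may also take square roots and draw uniform reals.

\paragraph{$\gamma$-DMDPs.}
Each action $a$ belongs to one state $s(a)$ and has a reward $r_a$ and a transition distribution $p(a)\in\R^n$. Every state has an action, and we assume $r\ne0$. Let $B_a$ be the row vector $(\one_{s(a)}-\gamma p(a))^\top$, where $\one_s$ is the indicator vector of $s$. Then $B_a\one=1-\gamma$, and $|B_au|\le\|u\|_\infty$ whenever $u\ge0$.

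A policy $\pi$ chooses one action per state, and $B_\pi$ is the square matrix formed by their rows. We use the following standard facts (see, e.g., \cite{Put94}). The matrix $B_\pi^{-1}$ is nonnegative with row sums $1/(1-\gamma)$. Also $|\det B_\pi|\ge(1-\gamma)^n$, as all eigenvalues have modulus at least $1-\gamma$. The values of $\pi$ are $v_\pi=B_\pi^{-1}r_\pi$, and they are at most the optimal values $v_*$. The \emph{gap} $\gap_a=B_av_*-r_a$ of every action is nonnegative, and a policy is optimal if and only if all its actions have gap zero.

\paragraph{Slacks.}
We work with points $y=(v,t)\in\R^{n+1}$ and rows $A_a=(B_a,-r_a)$. We call $A_ay$ the \emph{slack} of $a$. For $t=1$ it is the negative of the advantage of $a$. Let
\[
y_*=(v_*,1),\qquad y_\pi=(v_\pi,1),\qquad \phi(y)=\one^\top(v-tv_*).
\]
Note that $A_ay_*=\gap_a\ge0$ and $\phi(y_*)=0$. Thus moving in the direction $y_*$ decreases no slack and does not change $\phi$.

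\paragraph{Discarding Actions.}
Actions that have not been discarded are \emph{remaining}. The remaining set is \emph{safe} if it contains every action of gap zero. Bounds like the next two also underlie \cite{Ye05,Sch16,GST26}.

\begin{lemma}\label{lem:slack}
Suppose the remaining set is safe and all remaining actions have nonnegative slack at $y=(v,t)$. Then $\phi(y)\ge0$ and $|A_ay-t\,\gap_a|\le\phi(y)$ for every $a$.
\end{lemma}
\begin{proof}
Let $u=v-tv_*$, so that $A_ay=B_au+t\,\gap_a$. An optimal policy $\pi$ has $B_\pi u\ge0$. Hence $u\ge0$ and $|B_au|\le\one^\top u$.
\end{proof}

\begin{lemma}\label{lem:policy}
Let $\pi$ be a policy and $\epsilon_\pi=\|v_*-v_\pi\|_\infty$. Then $|A_ay_\pi-\gap_a|\le\epsilon_\pi$ for every $a$, and $(1-\gamma)\epsilon_\pi\le\max_s\gap_{\pi(s)}$. If the remaining set is safe and $A_ay_\pi\ge-\nu$ for all remaining $a$, then $(1-\gamma)\epsilon_\pi\le\nu$.
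\end{lemma}
\begin{proof}
The vector $u=v_*-v_\pi\ge0$ satisfies $B_au=\gap_a-A_ay_\pi$, which gives the first claim. For the other two, apply this identity to the actions of $\pi$, respectively of an optimal policy, and multiply by the inverse of that policy's matrix.
\end{proof}

\section{A Deterministic Algorithm}\label{sec:det}

In this section we prove Theorem~\ref{thm:det}. The algorithm increases a quadratic lower model of $\sum_a\log(A_ay)-\phi(y)$. Each action has an \emph{anchor} $\sigma_a>0$ and a \emph{deviation} $d_a=A_ay/\sigma_a-1$, and the model is
\[
F(y)=-\phi(y)+\sum_{a}\log\sigma_a+\sum_{a\text{ remaining}}(d_a-d_a^2).
\]
While the remaining set is safe, $F(\cdot,t)$ is strictly concave. Its maximizer $\hat v(t)$ is determined by
\begin{equation}\label{eq:flux}
\sum_{a\text{ remaining}}x_aB_a^\top=\one,\qquad\text{where }x_a=\frac{1-2d_a}{\sigma_a}=\frac3{\sigma_a}-\frac{2A_ay}{\sigma_a^2}.
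\end{equation}
In particular, $\hat v(t)$ is affine in $t$ and can be computed without knowing $v_*$.

\begin{algorithm}[ht]
\caption{Solving $\gamma$-DMDPs deterministically}\label{alg:det}
$y\gets(\one,0)$, and $\sigma_a\gets1-\gamma$ for every $a$.\;
\While{true}{
 Move $y=(v,t)$ along the segment to $(\hat v(t),t)$ and then along the ray $\{(\hat v(t'),t'):t'\ge t\}$. Stop at the first point, possibly the initial one, where some remaining $a$ has $|d_a|=1/4$.\;
 \lIf{there is no such point}{\Return any policy of remaining actions}
 Choose one such $a$ and set $\sigma_a\gets A_ay$. If $\sigma_a>M$, discard $a$.\;
}
\end{algorithm}

\begin{lemma}\label{lem:detiter}
Algorithm~\ref{alg:det} returns an optimal policy after $O(mL)$ iterations.
\end{lemma}
\begin{proof}
We show by induction that the remaining set is safe and that each completed iteration increases $F$ by at least $1/50$. Remaining actions always have $|d_a|\le1/4$, so their slacks and their $x_a$ are positive.

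On the segment, $F$ does not decrease, by concavity. On the ray, whose direction we write as $\dot y=(\dot v,1)$, equation \eqref{eq:flux} shows that the derivative of $F$ is
\[
\sum_a x_aA_a\dot y-\phi(\dot y)=\sum_ax_a\big(A_a\dot y-B_a(\dot v-v_*)\big)=\sum_ax_a\gap_a\ge0 .
\]
Changing the anchor increases $F$ by $\log(1+d_a)-d_a+d_a^2$, which exceeds $1/50$ for $d_a=\pm1/4$. Discarding $a$ afterwards does not change $F$.

Initially $F=m\log(1-\gamma)-n$. All anchors are at most $5M/4$, so $F\le m\log(2M)-\phi(y)$ at all times. After $k$ anchor changes we therefore have
\[
k/50+\phi(y)\le m\log\frac{2M}{1-\gamma}+n=O(mL),
\]
and the right side is at most $M/2$. By Lemma~\ref{lem:slack}, $k=O(mL)$, and an action of slack more than $M$ has positive gap. So the remaining set stays safe.

If the movement never stops, then $A_a\dot y=0$ for all remaining $a$. Every policy of remaining actions then has values $\dot v$. One of these policies is optimal, so all of them are.
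\end{proof}

To implement the iterations we use the following fact \cite[Corollary 1.2]{Uzn26}: an $N\times\lceil\sqrt N\rceil$ matrix can be multiplied by a $\lceil\sqrt N\rceil\times N$ matrix in $N^{2+o(1)}$ arithmetic operations.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Given the slack vectors of $y$, $(\hat v(0),0)$, and $(\hat v(1),1)$, an iteration takes $O(m)$ time. By Lemma~\ref{lem:detiter}, it remains to update the last two vectors $O(mL)$ times.

For the second bound, maintain the inverse of $\sum_{a\text{ remaining}}B_a^\top B_a/\sigma_a^2$ by the Sherman--Morrison formula. This takes $O(mn^2)$ time initially, after which \eqref{eq:flux} is solved in $O(mn)$ time per iteration.

For the first bound, write \eqref{eq:flux} as the system
\[
x+Wq=b,\qquad q-Bv=-tr,\qquad B^\top x=\one
\]
in the unknowns $(x,q,v)$. Here $W$ is diagonal, and $(W_{aa},b_a)$ is $(2/\sigma_a^2,3/\sigma_a)$ for remaining $a$ and $(0,0)$ otherwise. The matrix $K$ of this system is nonsingular because $B^\top WB\succ0$. An iteration changes one entry of $K$, in some row $i$, and entry $i$ of the right side. Each solution therefore changes by a multiple of column $i$ of the old $K^{-1}$, and the multiple is found from one scalar equation.

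We obtain these columns as in \cite{San04}. Store the inverse of an earlier matrix $K_0$, and write $K=K_0+UV^\top$, where $U$ and $V$ have $k\le\sqrt m$ columns with one nonzero entry each. Then
\[
K^{-1}=K_0^{-1}-K_0^{-1}U\,(I+V^\top K_0^{-1}U)^{-1}\,V^\top K_0^{-1}.
\]
The $k\times k$ inverse is extended in $O(k^2)$ time per iteration, and a column of $K^{-1}$ costs $O(mk)$. Every $\lfloor\sqrt m\rfloor$ iterations we evaluate the whole formula in $m^{2+o(1)}$ time and replace $K_0$ by $K$. The amortized cost of an iteration is $m^{1.5+o(1)}$, and the first inversion takes $O(m^{2.5})$ time.
\end{proof}

\section{A Randomized Algorithm}\label{sec:rand}

In this section we prove Theorem~\ref{thm:rand}. Besides $y$, we maintain an invertible matrix $E\in\R^{(n+1)\times(n+1)}$ such that the ellipsoid $\{y+Ez:\|z\|\le1\}$ has nonnegative slacks. Every ordinary step changes $y$ or $E$ slightly and increases a potential that rewards the volume of this ellipsoid. Occasional \emph{jumps} increase $t$ by an unbounded factor.

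We define the potential in Section~\ref{sec:pot} and the algorithm in Section~\ref{sec:alg}. We bound the number of steps in Section~\ref{sec:steps}, the number of jumps in Section~\ref{sec:rounds}, and the work in Section~\ref{sec:impl}. The parameters are
\[
\ell=\lceil\log^2(mL)\rceil,\quad \lambda=n/m,\quad \tau=\ell^{-6},\quad\eta=\ell^{-8},\quad R=n\ell,\quad N=\lceil nL\ell^{12}\rceil .
\]
Note that $\ell=\Lambda^{o(1)}$, $N<2^{\ell-1}$, and $\poly(mL)e^{-\ell}=o(1)$. We analyze only the first $N$ steps, and we will show that the algorithm stops earlier.

\subsection{The Potential}\label{sec:pot}

The \emph{rows} are the remaining actions and one more row $A_0=(0,\dots,0,1)$, whose slack is $t$ and which is never discarded. Sums over $a$ range over the rows. Let
\[
\xi_a=\frac{\|A_aE\|^2}{(A_ay)^2},\qquad f_a=\lambda\log(A_ay)-\frac\lambda\ell(1+\xi_a)^\ell .
\]
We would like to increase $2\log|\det E|-\phi(y)+\sum_af_a$. As in Section~\ref{sec:det}, we replace each $f_a$ by a lower model.

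Let $y_i$ be the point after the move of step $i$, and let $y_0$ be the initial point. To \emph{reset} row $a$ in step $i$ means the following. If $a\ne0$ and $A_ay>M$, discard $a$. Otherwise set $i_a\gets i$ and $\sigma_a\gets A_ay$, and set $\bar\xi_a$ to an estimate of $\xi_a$ within a factor $1\pm\eta$. Define
\[
\bA_a=A_a/\sigma_a,\qquad w_a=\lambda(1+\bar\xi_a)^{\ell-1}\ge\lambda,\qquad c_a=\lambda+2w_a\bar\xi_a .
\]
For $0\le k<\ell$, the \emph{checkpoint} $b_k$ is the last completed step whose index is a multiple of $2^k$, or $0$ if there is none. The deviations of row $a$ are
\[
\alpha_a=\|\bA_aE\|^2-\bar\xi_a,\qquad d_{a,k}=\bA_a(y-y_{\max\{i_a,b_k\}}).
\]
Since $b_{\ell-1}=0$, the deviation $d_a=d_{a,\ell-1}$ equals $\bA_ay-1$. With $D_a=\alpha_a^2+\sum_kd_{a,k}^2$, the model and the potential are
\begin{align*}
\psi_a&=\lambda\log\sigma_a-\tfrac\lambda\ell(1+\bar\xi_a)^\ell+c_ad_a-w_a\alpha_a-\ell^2w_aD_a,\\
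\Psi&=2\log|\det E|-\phi(y)+\sum_a\psi_a+\lambda\log(2M)\cdot\#\{\text{discarded actions}\}.
\end{align*}
The terms $d_{a,k}^2$ with $k<\ell-1$ are there so that moving a checkpoint releases enough potential to pay for tracking the slacks.

The gradient of $\Psi$ in $y$, in the coordinates given by $E$, is
\[
g=\Gamma-E^\top\nabla\phi,\qquad\text{where }\ \Gamma=E^\top\sum_ax_aA_a^\top,\qquad x_a=\frac1{\sigma_a}\Big(c_a-2\ell^2w_a\sum_kd_{a,k}\Big).
\]
Only the last entry of $\nabla\phi=(\one,-\one^\top v_*)$ is unknown. Hence, for the unit vector $e=(A_0E)^\top/\|A_0E\|$, the component
\begin{equation}\label{eq:gperp}
g_\perp=(I-ee^\top)g=(I-ee^\top)\big(\Gamma-E^\top(\one,0)\big)
\end{equation}
does not involve $v_*$. Finally, with $w_a^\circ=\lambda(1+\xi_a)^{\ell-1}$, let
\[
H=\sum_aw_a(\bA_aE)^\top(\bA_aE),\qquad H^\circ=\sum_aw^\circ_a\frac{(A_aE)^\top(A_aE)}{(A_ay)^2}.
\]
The algorithm maintains the invariants
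\begin{equation}\label{eq:inv}
|d_{a,k}|\le2\ell\tau,\qquad|\alpha_a|\le2\tau,\qquad0\le\bar\xi_a\le1,\qquad\|H^\circ\|\le2 .
\end{equation}

\begin{lemma}\label{lem:basic}
If \eqref{eq:inv} holds, then:
\begin{enumerate}
\item[(a)] $\frac12\ell^2w_aD_a\le f_a-\psi_a\le2\ell^2w_aD_a$.
\item[(b)] $w_a=(1\pm o(1))w_a^\circ$ and $(1-o(1))H^\circ\preceq H\preceq(1+o(1))H^\circ$. Moreover $\xi_a\le1/2$, $\|\bA_aE\|\le1$, $w_a=O(\ell)$, and $\sum_aw_a=O(n\ell)$.
\item[(c)] $w_a/(2\ell)\le\sigma_ax_a\le4w_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $A_ay=\sigma_a(1+d_a)$ and $\xi_a=(\bar\xi_a+\alpha_a)(1+d_a)^{-2}=\bar\xi_a+O(\ell^{-5})$. Regard $f_a$ as a function of $(d_a,\alpha_a)$. Its first-order Taylor polynomial at $0$ is $\psi_a+\ell^2w_aD_a$, and its second derivatives in the range \eqref{eq:inv} are $O(\ell w_a)$. This gives (a).

The same formulas give the first two claims of (b). Next, $w_a^\circ\xi_a\le\|H^\circ\|\le2$. This rules out $\xi_a>1/2$, because $(3/2)^{\ell-1}>4m$, and so $\|\bA_aE\|\le1$. Distinguishing whether $\xi_a\le1/\ell$ shows that $w_a^\circ\le3\lambda+\ell w_a^\circ\xi_a$. The last two claims follow, since $\sum_aw_a^\circ\xi_a=\tr H^\circ\le2(n+1)$.

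For (c), distinguishing whether $\bar\xi_a\le1/\ell$ shows that $w_a/\ell\le c_a\le3w_a$, and $|\sigma_ax_a-c_a|\le4w_a/\ell^2$.
\end{proof}

\subsection{The Algorithm}\label{sec:alg}

Algorithm~\ref{alg:rand} uses the following estimates, which we implement in Section~\ref{sec:impl}.
\begin{enumerate}
\item[(E1)] A \emph{shape test} reports one of three true statements, together with a unit vector $z$ in the first two cases: (i) $z^\top Hz\ge1.4$; (ii) $\|H\|\le1.6$ and $z^\top Hz\le0.6$; (iii) $0.4I\preceq H\preceq1.6I$.
\item[(E2)] A vector $\hat\Gamma$ satisfies $\|\hat\Gamma-\Gamma\|\le\ell^{-2}$. Substituting it into \eqref{eq:gperp} defines $\hat g_\perp$.
\item[(E3)] For any requested row, $\|A_aE\|^2$ is estimated within a factor $1\pm\eta$. This provides $\bar\xi_a$ in a reset, and it provides $\alpha_a$ within $\pm\eta$.
\end{enumerate}

\begin{algorithm}[ht]
\caption{Solving $\gamma$-DMDPs with randomization}\label{alg:rand}
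Order the actions of each state uniformly at random.\;
$t\gets\frac{1-\gamma}{2\|r\|_\infty}$, $y\gets(\one,t)$, $E\gets\Lambda^{-2}\mathrm{diag}(1,\dots,1,t)$, $T\gets0$. Reset all rows, with $\bar\xi_a=\xi_a$.\;
\For{$i=1,2,\dots$}{
 \lIf(\tcp*[f]{shrink}){the shape test reports (i)}{$E\gets E(I-\eta zz^\top)$}
 \lElseIf(\tcp*[f]{expand}){it reports (ii)}{$E\gets E(I+\eta zz^\top)$}
 \lElseIf(\tcp*[f]{center}){$\|\hat g_\perp\|\ge2\ell^{-2}$}{$y\gets y+\eta E\hat g_\perp/\|\hat g_\perp\|$}
 \lElseIf(\tcp*[f]{advance}){$t<T$}{$y\gets y+\eta Ee$}
 \lElse{\texttt{Jump}()}
 \If{the move was a shrink or an expand}{
  Let $h_a=\bA_aEz$, for the $E$ before the move. Draw $k\in\{1,\dots,\ell\}$ with $\Pr[k\ge k']=2^{1-k'}$.\;
  \emph{Examine} each row with $h_a^2>2^{-k}$: estimate $\alpha_a$, and reset $a$ if the estimate exceeds $\tau$ in absolute value.\;\label{line:alpha}
 }
 Let $2^j$ be the largest power of two dividing $i$. Reset each row with $|d_{a,j}|>\tau$.\;\label{line:d}
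 Set $b_0,\dots,b_j\gets i$.\;\label{line:check}
}
\BlankLine
\Fn{\emph{\texttt{Jump}()}}{
 Give up if there have already been $R$ jumps.\;
 Let $\pi$ choose the first remaining action of each state.\;
 $\theta_0\gets$ the maximum of $|A_ay_\pi|$ over $n$ independent uniform remaining actions.\;
 $\nu\gets\max\{m\theta_0,\ \max_{a\text{ remaining}}(-A_ay_\pi)\}$. If $\nu=0$, stop and output $\pi$.\;
 $\theta\gets2\nu/(1-\gamma)$. Discard every action with $A_ay_\pi>\theta$.\;
 $t'\gets\max\{t,1/(\Lambda^5\theta)\}$ and $J\gets I+(t'/t-1)y_\pi A_0$.\;
 $y\gets Jy$, $E\gets JE$, $T\gets\Lambda^{10}t'$. Reset row $0$.\;
}
\end{algorithm}

A jump changes $t$ to $t'$, an advance increases $t$ by at most $\eta t$, and no other move changes $t$. We treat a jump and its reset of row $0$ as one operation. A \emph{round} lasts from the start of one jump to the start of the next.

A run is \emph{accurate} as long as (E1)--(E3) hold, the rows required in each line are listed correctly, and the following holds.
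\begin{enumerate}
\item[(E4)] Over any interval of steps in which row $a$ is neither examined nor reset, those values $h_a^2$ that exceed $2^{-\ell}$ sum to at most $\ell$.
\end{enumerate}
The \emph{window} of step $i$ is the interval $(i-2^j,i]$, with $j$ as in Line~\ref{line:d}. Let $U_i$ be the set of rows that were reset or discarded in this window. For the other rows let $\delta_a=\bA_a(y_i-y_{i-2^j})$, and let $\D_i=\sum_{a\notin U_i}w_a\delta_a^2$.

\subsection{Bounding the Number of Steps}\label{sec:steps}

In this section we prove the following lemma.

\begin{lemma}\label{lem:steps}
In an accurate run, the remaining set is safe and $0\le\phi(y)\le M/2$ throughout. The run has fewer than $N$ steps and $\Ot(mL)$ resets, and $\sum_i\D_i=\Ot(nL)$.
\end{lemma}

We use three helper lemmas. The first shows that an advance increases $\Psi$, although the algorithm cannot compute the derivative in that direction.

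\begin{lemma}\label{lem:center}
Suppose that \eqref{eq:inv} holds, $H\succeq0.4I$, and $\|g_\perp\|\le3\ell^{-2}$. Then $g^\top e\ge\ell^{-2}$, and $\sigma_a\ge\Lambda^{-2}$ for every remaining action.
\end{lemma}
\begin{proof}
Let $z\ne0$ satisfy $A_aEz\ge0$ for all rows. Then $0\le\bA_aEz\le\|z\|$, so Lemma~\ref{lem:basic}(c) gives
\begin{equation}\label{eq:key}
\Gamma^\top z\ge\frac1{2\ell}\sum_aw_a\bA_aEz\ge\frac{z^\top Hz}{2\ell\|z\|}\ge\frac{\|z\|}{5\ell}.
\end{equation}
First take $z=E^{-1}y_*$. Then $g^\top z=\Gamma^\top z$ and $0<e^\top z\le\|z\|$. Hence $(g^\top e)(e^\top z)\ge(\frac1{5\ell}-\frac3{\ell^2})\|z\|$, which proves the first claim.

Next take $z=E^{-1}(\one,0)$. Then $e^\top z=0$, and $X=\Gamma^\top z$ equals $(1-\gamma)\sum_{a\ne0}x_a$. By \eqref{eq:key},
\[
X-n=g_\perp^\top z\le3\ell^{-2}\|z\|\le X/2 .
\]
So $x_a\le2n/(1-\gamma)$, and therefore $\sigma_a\ge\lambda/(2\ell x_a)\ge1/(4\ell\Lambda)\ge\Lambda^{-2}$.
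\end{proof}

Whenever an accurate run satisfying \eqref{eq:inv} advances or jumps, the hypotheses of Lemma~\ref{lem:center} hold.

\begin{lemma}\label{lem:inv}
An accurate run maintains \eqref{eq:inv}.
\end{lemma}
\begin{proof}
Initially all deviations are zero. Every action has slack in $[\frac{1-\gamma}2,\frac32]$ and $\|A_aE\|\le3\Lambda^{-2}$. Thus every row has $\xi_a\le36(m\Lambda)^{-2}$, and $\tr H^\circ\le1$.

We proceed by induction and first record the effect of a move. A center or advance changes each $d_{a,k}$ by at most $\eta$ and fixes $\alpha_a$. A shrink or expand changes $\alpha_a$ by $(\mp2\eta+\eta^2)h_a^2$ and fixes $d_{a,k}$. A jump multiplies both $A_0y$ and $A_0E$ by $t'/t$. After its discards, every remaining action has $|A_ay_\pi|\le\theta$. Since $(t'-t)\theta\le\Lambda^{-5}$, $\|A_0E\|\le t$, and $\sigma_a\ge\Lambda^{-2}$, these actions satisfy
\begin{equation}\label{eq:jump}
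|\bA_a(Jy-y)|\le\Lambda^{-3},\qquad\|\bA_a(JE-E)\|\le\Lambda^{-3}.
\end{equation}

Write $H^\circ=G^\top G$, where $G$ has rows $\sqrt{w_a^\circ}A_aE/(A_ay)$. A shrink does not increase any $\xi_a$. It therefore scales the rows of $G$ by factors at most $1$ and multiplies $G$ by a contraction. Discards only delete rows of $G$, and other resets do not affect it. Any other move starts with $\|H^\circ\|\le1.6+o(1)$ and changes each $\xi_a$ by $O(\eta)$. It scales the rows of $G$ by $1\pm o(1)$. In addition, an expand multiplies $G$ by a matrix of norm $1+\eta$, and a jump adds a matrix of Frobenius norm $O(\sqrt{n\ell}\Lambda^{-3})$. In all cases $\|H^\circ\|\le2$ persists. This implies $\xi_a\le1/2$, so resets give $\bar\xi_a\le1$.

At the end of step $i$, the binary expansion of $i$ splits $(b_k,i]$ into at most $\ell$ windows. If such a window ends after $i_a$, then row $a$ passed the test in Line~\ref{line:d} at its end, so the part of the window after $i_a$ contributes at most $\tau$ to $|d_{a,k}|$. Hence $|d_{a,k}|\le\ell\tau$, and the next move adds at most $\eta$.

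Finally, $|\alpha_a|\le\tau+\eta$ after row $a$ is examined or reset. Until this happens again, (E4) shows that the values $h_a^2$ sum to at most $\ell+2$, including the current step and the values at most $2^{-\ell}$. By \eqref{eq:jump}, jumps contribute at most $3R\Lambda^{-3}$. So $|\alpha_a|\le\tau+\eta+3\eta(\ell+2)+3R\Lambda^{-3}\le2\tau$.
\end{proof}

\begin{lemma}\label{lem:gain}
In an accurate run, no discard decreases $\Psi$, and $\Psi$ increases by at least:
\begin{enumerate}
\item[(a)] $\ell^{-10}/2$ in each shrink, expand, center, or advance;
\item[(b)] $(2+\lambda)\log(t'/t)-1$ in each jump;
\item[(c)] $\lambda\tau^2$ in each reset in Line~\ref{line:alpha} or~\ref{line:d} that is not a discard;
\item[(d)] $\D_i$ in Line~\ref{line:check} of step $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
A remaining action has $\sigma_a\le M$, and hence $\psi_a\le f_a\le\lambda\log(2M)$. So discards do not decrease $\Psi$.

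(a) Replacing $E$ by $E(I\pm\eta zz^\top)$ changes $\Psi$ by
\[
2\log(1\pm\eta)-(1+o(1))(\pm2\eta+\eta^2)z^\top Hz=\pm2\eta(1-z^\top Hz)+o(\eta)\ge\eta/2 .
\]
A center or advance adds $\eta Ez$ to $y$ for a unit vector $z$. We have $g^\top z\ge\ell^{-2}$, by (E2) or Lemma~\ref{lem:center} respectively. As $\Psi$ is quadratic in $y$, it changes by $\eta g^\top z-\ell^3\eta^2z^\top Hz\ge\ell^{-10}/2$.

(b) We have $\det J=t'/t$. Since $\phi(y_\pi)\le0$, the value $\phi(y)$ does not increase. By \eqref{eq:jump}, the terms $\psi_a$ of the actions change by $O(\Lambda^{-3}\sum_aw_a)=o(1)$ in total. The value $f_0$ increases by $\lambda\log(t'/t)$. Before the jump $\psi_0\le f_0$, and after the reset $\psi_0\ge f_0-2\ell^2w_0\eta^2=f_0-o(1)$.

(c) The reset does not change $f_a$, and it changes $w_a$ by a factor $1\pm o(1)$. We have $D_a\ge\tau^2/4$ before it and $D_a\le\eta^2$ after it. By Lemma~\ref{lem:basic}(a), the gain is at least $\ell^2w_a(\tau^2/8-3\eta^2)\ge\lambda\tau^2$.

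(d) This line sets $d_{a,0},\dots,d_{a,j}$ to zero and changes nothing else. Before it, $d_{a,j}=\delta_a$ for $a\notin U_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:steps}]
Let $\Psi'=\Psi-(2+\lambda)\log t$. The initial estimates in Lemma~\ref{lem:inv}, together with $\phi(y_0)\le2n$, show that $\Psi'\ge-O(nL)$ at the start.

Suppose the remaining set has been safe so far. Consider the square matrix formed by $A_0$ and the rows of an optimal policy. Its determinant is at least $(1-\gamma)^n$ in absolute value. Its product with $E$ has one row of norm at most $t$ and $n$ rows of norm at most $2M$. Hadamard's inequality gives $|\det E|\le(2M/(1-\gamma))^nt$. Also $\psi_0\le\lambda\log t$, and each action contributes at most $\lambda\log(2M)$ to $\Psi$. Hence $\Psi'\le O(nL)-\phi(y)$.

Each jump lowers $\Psi'$ by at most $1$. There are no advances before the first jump, and the advances of one round multiply $t$ by at most $2\Lambda^{10}$. Therefore, at every moment,
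\[
\phi(y)+\big(\text{total gain so far from (a), (c), and (d) of Lemma~\ref{lem:gain}}\big)\le O(nL+RL)=O(nL\ell).
\]
Lemma~\ref{lem:slack} gives $\phi(y)\ge0$, and the display gives $\phi(y)\le M/2$. By the same lemma, an action discarded in a reset has $\gap_a\ge M/(2t)$. In a jump, Lemma~\ref{lem:policy} gives $\epsilon_\pi\le\theta/2$, so an action discarded there has $\gap_a\ge\theta/2>0$. Thus safety persists.

The display now bounds the number of steps by $O(nL\ell^{11})<N$, the number of resets by $O(nL\ell/(\lambda\tau^2)+m+R)$, and $\sum_i\D_i$ by $O(nL\ell)$.
\end{proof}

\subsection{Bounding the Number of Rounds}\label{sec:rounds}

The idea that a random policy survives long is from \cite{GST26}. We use one fixed random order, so that the policy changes rarely and its values can be updated cheaply. Call an action a \emph{record} if its gap is strictly smaller than the gaps of all earlier actions of its state. The $k$th action is a record with probability at most $1/k$, so the expected total number of records is at most $n(1+\log m)$.

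\begin{lemma}\label{lem:rounds}
In an accurate run, any output policy is optimal, and the total number of single-state changes of $\pi$ between consecutive jumps is at most twice the number of records. The probability that a run is accurate and gives up is $o(1)$.
\end{lemma}
\begin{proof}
If $\nu=0$, then $\epsilon_\pi=0$ by Lemma~\ref{lem:policy}, so the output is optimal.

Let $t_k$ be the value of $t$ at the start of jump $k$, and let $X_k$ be the set of actions discarded by then. If jump $k$ uses the value $\theta$, then $t_{k+1}\ge\max\{\Lambda^{10}t_k,\Lambda^5/\theta\}$. By Lemmas~\ref{lem:slack} and~\ref{lem:steps}, every $a\notin X_{k+1}$ has
\begin{equation}\label{eq:alive}
\gap_a\le3M/t_{k+1}\le3\theta/\Lambda^3 .
\end{equation}
Together with the lower bounds on the gaps of discarded actions in the proof of Lemma~\ref{lem:steps}, this gives
\[
X_k\subseteq\{a:\gap_a\ge M/(2t_k)\}\subseteq X_{k+1}.
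\]
Fix a state $s$. Its first action of gap below $M/(2t_k)$ is a record. By the inclusions, this action lies weakly between the choices $\pi(s)$ at jumps $k$ and $k+1$. Since $\pi(s)$ only moves forward in the order, each record is charged for at most two changes.

Call a jump \emph{lucky} if at least a $\frac1{2n}$ fraction of the remaining actions have $|A_ay_\pi|\ge\theta_0$. By a union bound over the $n$ samples, this has probability at least $1/2$ given the past. Consider a completed round that starts with a lucky jump.
\begin{itemize}
\item If $\epsilon_\pi\ge\nu/(2m)$, then by Lemma~\ref{lem:policy} some action of $\pi$ has gap at least $(1-\gamma)\nu/(2m)\ge\theta/(4\Lambda^2)$. By \eqref{eq:alive}, it is discarded during the round, and so $\pi$ changes.
\item Otherwise $-A_ay_\pi\le\epsilon_\pi<\nu$ for all $a$, so $\nu=m\theta_0$ and $\epsilon_\pi<\theta_0/2$. Every action with $|A_ay_\pi|\ge\theta_0$ then has gap at least $\theta_0/2=\theta/(4\Lambda)$. By \eqref{eq:alive}, the round discards at least a $\frac1{2n}$ fraction of the remaining actions.
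\end{itemize}
The second case occurs at most $2n\log m=o(R)$ times. By Markov's inequality, there are at most $R/10$ records with probability $1-o(1)$, and then the first case occurs at most $R/5$ times. On the other hand, the probability that there are $R$ jumps of which fewer than $R/3$ are lucky is $o(1)$, by Azuma's inequality.
\end{proof}

\subsection{Computing the Estimates}\label{sec:impl}

\begin{lemma}\label{lem:impl}
Algorithm~\ref{alg:rand} can be implemented so that a run is accurate with probability $1-o(1)$, and the expected work done while it is accurate is $\Ot((mn+n^3)L)$.
\end{lemma}

We use two tools. The first is a heavy hitter data structure, which we prove in Appendix~\ref{sec:hh}.

\begin{lemma}\label{lem:hh}
There is a data structure for at most $m+1$ row vectors $V_a\in\R^{n+1}$ that is built in $\Ot(mn)$ time and replaces or deletes a vector in $\Ot(n)$ time. Given $y$ and $\theta\ge0$, it lists $\{a:|V_ay|>\theta\}$ in time $\Ot(n)\cdot(1+\sum_a\min\{1,(V_ay)^2/\theta^2\})$, where $0/0=0$. These guarantees hold for $\poly(mL)$ operations with probability $1-o(1)$, even if the operations depend on earlier answers.
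\end{lemma}

The second is importance sampling. Let $W=\sum_aw_a=O(n\ell)$. A \emph{rate-$\kappa$ estimate} of a sum $\sum_aZ_a$ draws $q=\lceil\kappa W\rceil$ rows independently, with probabilities $w_a/W$, and adds up their terms $\frac{W}{qw_a}Z_a$. A binary tree of partial sums provides each draw in $O(\log m)$ time. The matrix Bernstein inequality \cite[Theorem 1.6]{Tro12} gives the following.

\begin{fact}\label{fact:bern}
Let the matrices $Z_a$ have at most $n+1$ rows and columns. Suppose that $\|Z_a\|\le\rho w_a$, and that $\sum_aZ_aZ_a^\top/w_a$ and $\sum_aZ_a^\top Z_a/w_a$ have norm at most $V$. Then a rate-$\kappa$ estimate has error $O(\sqrt{\ell V/\kappa}+\ell\rho/\kappa)$, except with probability $O(ne^{-\ell})$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:impl}]
We bound the probability of the first inaccuracy, so we may assume Lemmas~\ref{lem:steps} and~\ref{lem:inv} up to the current moment. Each estimate below uses fresh randomness and fails with probability at most $\poly(mL)e^{-\ell}$, so a union bound applies. We store all points $y_i$ and the data of all resets. Any current $d_{a,k}$, and the value $x_a$ at the end of any past step, can then be computed in $\Ot(n)$ time. We keep two copies of the structure of Lemma~\ref{lem:hh}, one for the vectors $\bA_a$ and one for the remaining actions' $A_a$. Each step lies in at most $\ell$ windows, so
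\begin{equation}\label{eq:sums}
\sum_i|U_i|=\Ot(mL),\qquad\sum_i(2^{j(i)}+\D_i)=\Ot(nL),
\end{equation}
where $2^{j(i)}$ is the length of the window of step $i$.

\medskip\noindent\emph{The shape test.}
Let $\tilde H$ be a rate-$\ell^2$ estimate of $H$. Fact~\ref{fact:bern} with $\rho=1$ and $V=3$ gives $\|\tilde H-H\|=o(1)$. We can multiply a vector by $\tilde H$ in $\Ot(n^2)$ time without forming the matrix. Apply the power method with a random start to $\tilde H$ and to $4I-\tilde H$. After $\Ot(1)$ iterations it gives unit vectors $z_+$ and $z_-$ whose Rayleigh quotients for $\tilde H$ are within $1/20$ of the largest and smallest eigenvalue \cite{KW92}. Report (i) with $z_+$ if $z_+^\top\tilde Hz_+\ge1.5$. Otherwise report (ii) with $z_-$ if $z_-^\top\tilde Hz_-\le0.5$, and (iii) if not.

\medskip\noindent\emph{Norms and resets.}
After each move, multiply $E$ by a fresh random sign matrix with $O(\ell/\eta^2)$ columns, in $\Ot(n^2)$ time. By the Johnson--Lindenstrauss lemma \cite{Ach03}, this gives (E3) for all rows, at a cost of $\Ot(n)$ per request. A reset therefore costs $\Ot(n)$.

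\medskip\noindent\emph{Line~\ref{line:alpha}.}
We list the examined rows by Lemma~\ref{lem:hh}. Since $\sum_ah_a^2\le\|H\|/\lambda\le3m/n$ and $\mathbb E[2^k]=\ell+1$, the expected cost is $\Ot(m)$. A row with $2^{-\ell}<h_a^2\le1$ is examined with conditional probability at least $h_a^2$. As $(1-p)e^p\le1$, the probability that (E4) fails for a given row and starting step is at most $e^{-\ell}$.

\medskip\noindent\emph{Line~\ref{line:d}.}
We test directly the rows that were already reset in the window. We find the others by querying $y_i-y_{i-2^j}$ with threshold $\tau$. The cost is $\Ot(n)\cdot(1+|U_i|+\D_i/(\lambda\tau^2))$, which sums to $\Ot(mnL)$ by \eqref{eq:sums}.

\medskip\noindent\emph{The gradient.}
Let $E_i$, $\Gamma_i$, and $X_a^i=x_aA_a^\top$ denote values at the end of step $i$, with $X_a^i=0$ for discarded actions. We compute $\hat\Gamma_0=\Gamma_0$ exactly, and we compute $\hat\Gamma_i$ from $\hat\Gamma_{i'}$, where $i'=i-2^j$. The difficulty is that the changes to $E$ can amplify the old error. We avoid this by estimating the gradient afresh in the few directions where $E$ has changed.

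Each move fixes $Eu$ for all $u$ orthogonal to one vector, namely $z$ for a shrink or expand and $e$ for a jump. Let $P$ be the orthogonal projection onto the span of these vectors over the window. It has rank at most $2^j$, and Gram--Schmidt computes it in $O(2^jn^2)$ time. Since $E_i(I-P)=E_{i'}(I-P)$, we have
\begin{equation}\label{eq:rec}
\Gamma_i=(I-P)\Gamma_{i'}+\sum_aZ_a,\qquad Z_a=(I-P)E_i^\top(X_a^i-X_a^{i'})+PE_i^\top X_a^i,
\end{equation}
where the sum is over the rows present at the end of step $i'$. We add up the terms with $a\in U_i$ exactly and sample the others.

Let $a\notin U_i$, so that $|\delta_a|\le\tau$. For $k\le j$, the deviation $d_{a,k}$ is zero at the ends of both steps $i'$ and $i$. For $k>j$, it changes by $\delta_a$. Lemma~\ref{lem:basic} thus gives
\[
\|Z_a\|\le w_a\big(2\ell^3|\delta_a|+4\|\bA_aE_iP\|\big).
\]
So Fact~\ref{fact:bern} applies with $\rho=O(1)$ and $V=O(\ell^6\D_i+\tr(PHP))=O(\ell^6(\D_i+2^j))$.

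To choose the rate, first take a rate-$\ell^2$ estimate $\tilde\D$ of $\D_i$. By Fact~\ref{fact:bern} with $\rho=1$ and $V=\D_i$, its error is at most $(\D_i+1)/2$. Hence $\D'=2^j+2\tilde\D$ satisfies $\max\{2^j,\D_i\}\le\D'=O(2^j+\D_i)$. A rate-$\ell^{14}\D'$ estimate of $\sum_{a\notin U_i}Z_a$ then has error $O(\ell^{-3.5})\le\ell^{-3}$.

Define $\hat\Gamma_i$ by substituting this estimate and $\hat\Gamma_{i'}$ into \eqref{eq:rec}. Its error exceeds that of $\hat\Gamma_{i'}$ by at most $\ell^{-3}$. The chain $i,i',\dots$ reaches $0$ in at most $\ell$ links, so (E2) holds. We apply $E_i^\top$ and $P$ only after summing over the rows, so the cost is $\Ot(n|U_i|+n^2(2^j+\D_i))$. By \eqref{eq:sums}, this sums to $\Ot((mn+n^3)L)$.

\medskip\noindent\emph{Jumps.}
We compute $B_\pi^{-1}$ once in $O(n^3)$ time and update it in $O(n^2)$ time per single-state change. By Lemma~\ref{lem:rounds}, the expected total cost is $\Ot(n^3)$. Both $\nu$ and the actions to discard are read off the list of remaining actions with $|A_ay_\pi|>m\theta_0$. By Lemma~\ref{lem:hh}, this list costs $\Ot(n)\cdot(2+\#\{a:|A_ay_\pi|>\theta_0\})$. In expectation, at most $m/n$ actions exceed the maximum of $n$ samples. The rest of a jump takes $\Ot(n^2)$ time, apart from $\Ot(n)$ per discard.

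\medskip
All other costs are $\Ot(m+n^2)$ per step in expectation, or $\Ot(n)$ per reset or discard. Lemma~\ref{lem:steps} completes the proof.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Run Algorithm~\ref{alg:rand} for at most four times the expected work in Lemma~\ref{lem:impl}, and abandon the run if it attempts an undefined operation. By Lemmas~\ref{lem:steps}, \ref{lem:rounds}, and~\ref{lem:impl} and Markov's inequality, it outputs an optimal policy with probability at least $3/4-o(1)$.

Given an output $\pi$, compute $v_\pi$ and check that $A_ay_\pi\ge0$ for every action of the input. This takes $O(n^3+mn)$ time. The check passes if $\pi$ is optimal, and by Lemma~\ref{lem:policy} only then. Repeat until a policy passes. The expected number of runs is $O(1)$.
\end{proof}

\appendix
\section{Listing Large Entries}\label{sec:hh}

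In this section we prove Lemma~\ref{lem:hh}. The construction is standard; see \cite{BLSS20} for a closely related one.

\begin{proof}[Proof of Lemma~\ref{lem:hh}]
Place the vectors at the leaves of a balanced binary tree, and draw independent uniform sign vectors $\chi_a\in\{\pm1\}^k$ with $k=O(\ell)$. Each node $u$ stores $S_u=k^{-1/2}\sum_a\chi_aV_a$, where the sum is over the leaves below $u$. This gives the stated times for building and updating.

For a query $y$, let $\mu_u=\sum_a(V_ay)^2$, summed over the same leaves. If $y$ and the vectors do not depend on the signs, then $\mu_u/2\le\|S_uy\|^2\le2\mu_u$ except with probability $e^{-\ell}$ \cite{Ach03}. Starting at the root, visit the children of every node with $\|S_uy\|^2>\theta^2/2$, and test each visited leaf exactly. If all estimates are good, every leaf with $|V_ay|>\theta$ is reached. Moreover, an expanded node has $\mu_u>\theta^2/4$, so its leaves contribute at least $1/4$ to $\sum_a\min\{1,(V_ay)^2/\theta^2\}$. This bounds the number of expanded nodes at each depth, and each of them costs $\Ot(n)$.

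For adaptivity, consider the ideal execution in which every query receives the correct list in sorted order. Its operations are independent of the signs. By a union bound, all estimates along it are good with probability $1-o(1)$. In that event the real execution coincides with the ideal one.
\end{proof}

\end{document}
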